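\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lf}{lf}
\DeclareMathOperator{\rf}{rf}
\DeclareMathOperator{\Fl}{Fl}

\title{The Regular Singular Inverse Problem in positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Galois groups of regular singular iterative differential equations over $K(t)$, for every algebraically closed field $K$ of positive characteristic. Three singular points suffice for every connected reductive group. As an application, all but finitely many finite simple groups of Lie type of a given rank are Galois groups of tame three-point covers of the projective line in their defining characteristic.
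\end{abstract}

\maketitle

\section{Introduction}

Every linear algebraic group over $\mathbb{C}$ is the Galois group of a Fuchsian equation over $\mathbb{C}(t)$, that is, of a linear differential equation whose singular points are all regular singular. C. and M. Tretkoff \cite{TT79} derived this from the Riemann--Hilbert correspondence, and T. Serafini and M. Wibmer \cite{SW} extended it to all algebraically closed fields of characteristic zero.

In characteristic $p>0$ one works with iterative differential equations. B.H. Matzat and M. van der Put \cite{MvdP03a}, \cite{MvdP03b} realized all reduced linear algebraic groups by such equations, and S. Ernst \cite{Ern11} solved all embedding problems with reduced kernel. These theorems allow irregular singularities. The counterpart of the topological fundamental group, however, is the Tannakian group of the \emph{Fuchsian} equations, whose group of components is the tame fundamental group \cite{Kin15}. There is no Riemann--Hilbert correspondence to compute it, and few of its quotients are known.

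The closest earlier work is \cite{vdP19}. There van der Put shows that the identity component of a Fuchsian Galois group must be generated by tori. He constructs examples by reducing $p$-adic hypergeometric equations and, over complete nontrivially valued fields of constants, by rigid uniformization. The second method gives the groups in question as \emph{subquotients} of Fuchsian Galois groups. He also notes that projective systems, the usual tool of the subject, do not seem to produce Fuchsian equations, and that such equations seem to be scarce over $\Fbar$. We solve the inverse problem completely, over all algebraically closed fields of constants.

\medskip
\textbf{Theorem A:} \textit{Let $K$ be an algebraically closed field of characteristic $p>0$. A reduced linear algebraic group $\G$ over $K$ is the Galois group of a Fuchsian iterative differential equation over $K(t)$ if and only if $\G$ has no quotient $\ZZ/p\ZZ$ and $\G^\circ$ has no quotient $\mathbb{G}_a$.}

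\medskip
\textbf{Theorem B:} \textit{Every connected reductive group over $K$ is the Galois group of a Fuchsian iterative differential equation over $K(t)$ with no singular points other than $0,1,\infty$.}

\medskip
Theorem A follows from a criterion for Fuchsian embedding problems with connected kernel and finite cokernel (Theorem \ref{thm embedding}). A periodic version of the construction behind Theorem B has a consequence in usual Galois theory.

\medskip
\textbf{Theorem C:} \textit{Fix $r\ge1$. All but finitely many finite simple groups of Lie type of rank at most $r$ are quotients of the tame fundamental group of $\PP^1_{\Fbar}\setminus\{0,1,\infty\}$, where $p$ is the defining characteristic of the group.}

\medskip
The prime $p$ is not fixed here. For example, the theorem applies to $E_8(q)$ for all sufficiently large prime powers $q$. Tame covers lift to characteristic zero \cite{SGA1}, so these groups belong to three-point covers with good reduction at $p$. For comparison, M. Nori's covers of the affine line with groups of Lie type \cite{Nor94} are wildly ramified, and the criteria for good reduction of M. Raynaud \cite{Ray99} and A. Obus \cite{Obu17} require cyclic Sylow $p$-subgroups.

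Our equations are given by projective systems. Their matrices have the form $\lambda(f)$, with $\lambda$ a cocharacter and $f$ a function, and are separated by long gaps. The use of gaps to make the Galois group large is due to Matzat and van der Put \cite{MvdP03a}. The new point is that after a gap the earlier matrices are remembered, at each singular point, only through a flag. If the next matrix respects these flags, the equation stays Fuchsian. For non-connected groups we use the equivariance condition of \cite{Mat01}, as does \cite{Ern11}. Theorem C uses Lang torsors, as does \cite{Nor94}, together with theorems of M. Larsen and R. Pink and of E. Hrushovski. The idea of obtaining Frobenius periodic objects from Hrushovski's theorem appears in \cite{EM10}.

We do not treat embedding problems with infinite cokernel, and we do not determine the least number of singular points for a general group.

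\section{Basics and Notation}

We refer to \cite{Mat01} and \cite{MvdP03a} for iterative Picard-Vessiot extensions (IPV-extensions) and their Galois theory. Throughout, $K$ is algebraically closed of characteristic $p>0$, and $k\subseteq K$ is the algebraic closure of the prime field. Algebraic groups are linear and reduced. The tori of a connected group generate a closed normal subgroup with unipotent quotient. So a connected group is generated by tori if and only if it has no quotient $\mathbb{G}_a$.

Let $F$ be the function field of a smooth projective connected curve $X$ over $K$, and put $F_n:=F^{p^n}$. The completed local ring at $x\in X$ is written $\OO_x=K[[z]]$. A separating element $z$ defines an iterative derivation by $\partial_z^{(m)}(z^a)=\binom{a}{m}z^{a-m}$, and the $\partial_z^{(m)}$ span the ring of differential operators of $F/K$. Operators of order less than $p^n$ are $F_n$-linear. An \textbf{iterative differential module} (ID-module) is a left module over this ring which has finite dimension over $F$.

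\begin{defn}
Let $S\subset X$ be finite and nonempty. An ID-module $M$ is \textbf{Fuchsian with singular points in $S$} if
\begin{enumerate}
\item $M$ contains an $\OO(X\setminus S)$-lattice stable under the differential operators of $X\setminus S$, and
\item for each $x\in S$, the module $M\otimes_FK((z))$ contains an $\OO_x$-lattice stable under all $z^m\partial_z^{(m)}$.
\end{enumerate}
We call $M$ and its IPV-extension \textbf{Fuchsian} if this holds for some $S$.
\end{defn}

Fuchsian modules are closed under direct sums, tensor products, duals and subquotients (see \cite{Kin15}, \cite{vdP19}). Hence every ID-module trivialized by a Fuchsian IPV-extension is Fuchsian. A finite Galois extension of $F$ is \textbf{tame} if it is at most tamely ramified at every point of $X$.

\begin{prop}\label{prop necessary}
Let $E/F$ be a Fuchsian IPV-extension with group $\G$. Then $\G^\circ$ is generated by tori, and the fixed field of $\G^\circ$ is tame over $F$.
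\end{prop}
\begin{proof}
\cite{vdP19}, Proposition 3.7, and \cite{Kin15}.
\end{proof}

\begin{lemma}\label{lem descent}
Let $L/F$ be a tame Galois extension and $M$ an ID-module over $F$. If $M\otimes_FL$ is Fuchsian over $L$, then $M$ is Fuchsian.
\end{lemma}
\begin{proof}
Since $M\subseteq M\otimes_FL$, it suffices to see that $M\otimes_FL$ is Fuchsian over $F$. Condition (1) holds once $S$ contains the branch points and the images of the singular points. For (2), choose local parameters with $z=s^e$ and $p\nmid e$. The operator $z^m\partial_z^{(m)}$ multiplies $s^a$ by $\binom{a/e}{m}$. Modulo $p$ this is a locally constant function of $a\in\ZZ_p$, hence a finite linear combination of the functions $\binom{a}{i}$. So a lattice stable under all $s^i\partial_s^{(i)}$ is stable under $z^m\partial_z^{(m)}$.
\end{proof}

For each group $\G$ we fix a faithful representation. If $\mu$ is a cocharacter of $\G$, let $\|\mu\|$ be the difference between its largest and its smallest weight there. Looking at matrix entries, we get for $g\in\G(K[[z]])$ and $N>\|\mu\|$:
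\begin{align*}\tag{$\ast$}
g\equiv1\bmod z^N\quad\Longrightarrow\quad\mu(z)\,g\,\mu(z)^{-1}\equiv1\bmod z^{N-\|\mu\|}.
\end{align*}

\section{Projective Systems with Gaps}

\begin{defn}
A \textbf{system} in $\G$ on $X\setminus S$ consists of integers $0\le n_0<n_1<\cdots$ and morphisms $D_j:X\setminus S\to\G$ with $D_j\in\G(F_{n_j})$. We always write
\[
Z_j:=D_0D_1\cdots D_{j-1},\qquad Z_0:=1.
\]
\end{defn}

This is a projective system in the sense of \cite{Mat01}, with the identity matrix at the levels other than the $n_j$. For a representation $V$ of $\G$ we get an ID-module $M(V):=V\otimes_KF$, on which an operator $\partial$ of order less than $p^{n_j}$ acts as $Z_j\circ\partial\circ Z_j^{-1}$. This does not depend on $j$, because $\partial$ commutes with $D_j$.

Fix $y\notin S$. The matrices $Z_jZ_j(y)^{-1}$ converge to some $Z\in\G(\OO_y)$, and the entries of $Z_j^{-1}Z$ are $p^{n_j}$-th powers. So $Z$ is a fundamental solution matrix, and $E:=F(Z)\subseteq K((z))$ is a separable IPV-extension of $F$. Its Galois group is a closed subgroup of $\G$, acting by $Z\mapsto Zg$. We call it the \textbf{group of the system}.

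\begin{lemma}\label{lem fuchsian}
Suppose that for every $x\in S$ and every $j$ there is a cocharacter $\mu$ of $\G$ with $Z_j\in\G(\OO_x)\,\mu(z)\,\G(K)$. Then each $M(V)$ is Fuchsian with singular points in $S$.
\end{lemma}
\begin{proof}
The lattice $V\otimes\OO(X\setminus S)$ satisfies condition (1). By assumption, $Z_j^{-1}(V\otimes\OO_x)=\bigoplus_iz^{a_i}\OO_xv_i$ for some $K$-basis $(v_i)$ of $V$. This lattice is stable under $z^m\partial_z^{(m)}$. Hence $V\otimes\OO_x$ is stable under $Z_j\circ z^m\partial_z^{(m)}\circ Z_j^{-1}$, for all $j$ and $m$.
\end{proof}

For $w\in\PP(V)(F)$, let $\hgt(w)$ be the degree of the pullback of $\OO(1)$ under $w:X\to\PP(V)$. For $D\in\G(F)$, let $\hgt_V(D)$ be the degree of the least effective divisor bounding the poles of the matrix of $D^{-1}$ on $V$. Then $\hgt(D^{-1}w)\le\hgt(w)+\hgt_V(D)$.

\begin{lemma}\label{lem height}
Let $w\in\PP(V)(F)$ and $w_j:=Z_j^{-1}w$.
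\begin{enumerate}
\item If $w_j$ is $F_{n_j}$-rational and $\hgt(w)+\sum_{l<j}\hgt_V(D_l)<p^{n_j}$, then $w_j$ is constant.
\item If $w_j$ and $w_{j+1}$ are constant, then $w_j$ is fixed by all elements $D_j(y)D_j(y')^{-1}$. If in addition $D_j$ is regular with value $1$ at some point of $X$, then $w_j=w_{j+1}$, and this point is fixed by all values of $D_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the number $\hgt(w_j)$ is divisible by $p^{n_j}$ and smaller than $p^{n_j}$. So it is zero. For (2), evaluate the equation $w_j=D_jw_{j+1}$ at the points where $D_j$ is regular.
\end{proof}

\begin{prop}\label{prop group}
The group of a system in $\G$ is all of $\G$ if the following conditions hold:
\begin{enumerate}
\item For every representation $V$ we have $\sum_{l<j}\hgt_V(D_l)=o(p^{n_j})$.
\item Every $D_j$ is regular with value $1$ at some point of $X$.
\item For every $j_0$, the values of the $D_j$ with $j\ge j_0$ generate a dense subgroup of $\G$.
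\end{enumerate}
\end{prop}
\begin{proof}
By Chevalley's theorem, the group of the system is the stabilizer of a point $v\in\PP(V)(K)$ for some $V$. The point $w:=Zv$ is Galois invariant, hence $F$-rational. Then $w_j=(Z_j^{-1}Z)v$ is $F_{n_j}$-rational. By Lemma \ref{lem height}, the $w_j$ with large $j$ all equal one constant point, and this point is fixed by $\G$. Thus $v=(Z_j^{-1}Z)^{-1}w_j=w_j$ is fixed by $\G$.
\end{proof}

\section{Reductive Groups and Three Singular Points}\label{sec three}

In this section $\G$ is connected and reductive, and $S\subset X$ consists of three points whose differences are torsion in the Jacobian. This condition is automatic if $X=\PP^1$ or $K=k$. We name the points $0,1,\infty$ and let $(x,y)$ run through the pairs $(0,1)$, $(1,\infty)$, $(\infty,0)$. Choose $e\ge1$ and functions $f_{xy}$ with divisor $e([x]-[y])$ and with value $1$ at the third point.

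\begin{defn}
A triple $(\B_x)_{x\in S}$ of Borel subgroups is \textbf{general} if the $\B_x$ are pairwise opposite and the three maximal tori $\T_{xy}:=\B_x\cap\B_y$ generate $\G$.
\end{defn}

\begin{lemma}\label{lem general}
The general triples are Zariski dense among all triples.
\end{lemma}
\begin{proof}
Fix opposite $\B_0,\B_\infty$ and put $\T:=\T_{\infty0}$. If $\B_1$ is opposite to both, then $\B_1=u\B_\infty u^{-1}=u'\B_0u'^{-1}$ with unique unipotent $u\in\B_0$ and $u'\in\B_\infty$. For $\B_1$ in a dense open set, $u$ has a nontrivial component in each simple root group $\U_\alpha$, and $u'$ has one in each $\U_{-\alpha}$.

The group generated by $\T$ and $\T_{01}=u\T u^{-1}$ is closed. Its unipotent part is $\T$-stable, and so is the product of the root groups which it contains (\cite{Hum81}, 28.1). It contains the elements $sus^{-1}u^{-1}$ for $s\in\T$. For general $s$ these have a nontrivial component in every simple root group. Hence it contains every $\U_\alpha$. In the same way $\T$ and $\T_{1\infty}$ generate a group containing every $\U_{-\alpha}$. The groups $\T$ and $\U_{\pm\alpha}$ generate $\G$.
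\end{proof}

Fix a finite set of strictly dominant cocharacters spanning the rational cocharacter space of a maximal torus. Given a general triple, transport these to cocharacters $\lambda$ of $\T_{xy}$ which are dominant for $\B_x$. Then $-\lambda$ is dominant for $\B_y$. Let $C_0,\dots,C_{m-1}$ be the list of all resulting elements $\lambda(f_{xy})\in\G(F)$, for the three pairs $(x,y)$. Their values generate $\G$. Let $c$ be the maximum of the numbers $e\|\lambda\|$, choose $a\ge1$ with $p^a>2c$, and put
\begin{align*}\tag{$\ast\ast$}
n_j:=aj^2,\qquad D_j:=(C_{j\bmod m})^{p^{n_j}}.
\end{align*}
This is a system, since $\lambda(f)^{p^n}=\lambda(f^{p^n})$.

\begin{lemma}\label{lem iwahori}
Let $x\in S$ and $I_x:=\{g\in\G(\OO_x)\mid g(x)\in\B_x\}$. Then $Z_j\in I_x\,\mu_j(z)$ for a $\B_x$-dominant cocharacter $\mu_j$ of a maximal torus of $\B_x$. The conjugacy class of $\mu_j$ does not depend on the triple, and $\mu_m$ is strictly dominant.
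\end{lemma}
\begin{proof}
If $\mu$ is dominant and $b\in\B_x(K)$, then $\mu(z)b\mu(z)^{-1}\in\B_x(\OO_x)\subseteq I_x$. Therefore the coset $I_x\mu(z)$ does not change when $\mu$ is conjugated by $\B_x(K)$.

We use induction on $j$, starting with $\mu_0=0$, and show at the same time that $\|\mu_j\|\le c\sum_{l<j}p^{n_l}$. This bound is smaller than $p^{n_j}$. Write $D_j=\lambda(f^{p^{n_j}})$.

If $x$ is neither the zero nor the pole of $f$, then $f(x)=1$. So $D_j\equiv1\bmod z^{p^{n_j}}$, and by $(\ast)$ we can take $\mu_{j+1}=\mu_j$.

Otherwise $\lambda$ is a cocharacter of a maximal torus $\T'\subseteq\B_x$, and $\lambda':=\operatorname{ord}_x(f)\lambda$ is strictly dominant for $\B_x$. We have $D_j=\epsilon\,\lambda'(z)^{p^{n_j}}$ with $\epsilon\in\T'(\OO_x)$. By the first paragraph we may assume that $\mu_j$ is a cocharacter of $\T'$. Then it commutes with $\epsilon$, and we can take $\mu_{j+1}=\mu_j+p^{n_j}\lambda'$. The last two assertions follow from this recursion.
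\end{proof}

\begin{thm}\label{thm reductive}
Let $S\subset X$ consist of three points whose differences are torsion. Then every connected reductive group over $K$ is the Galois group of a Fuchsian ID-module with singular points in $S$.
\end{thm}
\begin{proof}
Take the system $(\ast\ast)$ for a general triple. It is Fuchsian by Lemmas \ref{lem iwahori} and \ref{lem fuchsian}. We have $\hgt_V(D_l)=O(p^{n_l})$ and $n_j-n_{j-1}\to\infty$. Each $D_j$ has value $1$ at a point of $S$, and each $C_i$ is used infinitely often. So Proposition \ref{prop group} applies.
\end{proof}

For $X=\PP^1$ this is Theorem B.

\section{Tame Covers with Three Branch Points}

In this section the prime $p$ varies, $K=k=\Fbar$, $X=\PP^1$, $S=\{0,1,\infty\}$ and $U=X\setminus S$. Let $\G$ be the simply connected Chevalley group scheme over $\ZZ$ of an irreducible root system, of relative dimension $d$. Fix a split maximal torus and a Borel subgroup $\T\subset\B$, and put $\Fl:=\G/\B$. We fix a Euclidean norm on $X_*(\T)\otimes\mathbb{R}$ which is invariant under the Weyl group.

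We recall some facts from \cite{MT11}, Chapters 21--24. A Steinberg endomorphism $\sigma$ of $\G_k$ or of $\G^{\mathrm{ad}}_k$ has a \textbf{level} $|\sigma|>1$. After composition with an inner automorphism it preserves $\B$ and $\T$, and then it acts on $X_*(\T)\otimes\mathbb{R}$ as $|\sigma|$ times an isometry. Its group of fixed points has order between $(|\sigma|-1)^d$ and $(|\sigma|+1)^d$, and the derived subgroup has bounded index. For large level, $\G(k)^\sigma$ is quasisimple.

Call $\sigma$ \textbf{standard} if $\sigma=\tau\phi_q$, where $\phi_q$ is the $q$-power Frobenius map and $\tau$ is either a pinned automorphism or an exceptional isogeny with $\tau^2=\phi_p$, $p\le3$. The level is $q$ or $q\sqrt p$, respectively. Apart from finitely many, the finite simple groups of Lie type with the given root system are the central quotients of the groups $\G(k)^\sigma$ with $\sigma$ standard.

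We use two further results.

\begin{thm}[Larsen--Pink]\label{thm LP}
There is a representation $V_0$ of $\G^{\mathrm{ad}}$ over $\ZZ$ with the following property, for all $p$. Let $\Gamma\subset\G^{\mathrm{ad}}(k)$ be a finite subgroup such that every $\Gamma$-stable subspace of $V_0\otimes k$ is $\G$-stable. Then $\Gamma$ lies between $\G^{\mathrm{ad}}(k)^{\sigma'}$ and its derived subgroup, for some Steinberg endomorphism $\sigma'$.
\end{thm}
\begin{proof}
\cite{LP11}, Theorems 0.5 and 0.6.
\end{proof}

\begin{thm}[Hrushovski]\label{thm H}
Let $\alpha,\beta:\W\to\mathcal{X}$ be morphisms of separated schemes of finite type over $\ZZ$. Then there is a constant $q_0$ with the following property. Let $q\ge q_0$ be a power of a prime $p$ such that $\W_k$ and $\mathcal{X}_k$ are irreducible and $\alpha_k$ and $\beta_k$ are dominant. Then $\phi_q(\alpha(w))=\beta(w)$ for some $w\in\W(k)$.
\end{thm}
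\begin{proof}
This is the existence statement given by the twisted Lang--Weil estimates of \cite{Hru04}; see also \cite{SV22}.
\end{proof}

\begin{defn}
A \textbf{type} is a triple $\mu=(\mu_x)_{x\in S}$ of strictly dominant cocharacters of $\T$. A \textbf{block} of type $\mu$ is a morphism $D:U\to\G_k$ such that, for each $x\in S$,
\[
D=g_x\,\mu_x(z)\,c_x^{-1}\qquad\text{with }g_x\in\G(\OO_x),\ c_x\in\G(k).
\]
Its \textbf{left} and \textbf{right flags} are the points $\lf(D):=(g_x(x)\B)_x$ and $\rf(D):=(c_x\B)_x$ of $\Fl^3$. The block is \textbf{generating} if the elements $D(y)D(y')^{-1}$ generate $\G_k$.
\end{defn}

The flags are well defined, because for $b\in\G(k)$ the element $\mu_x(z)b\mu_x(z)^{-1}$ is integral exactly when $b\in\B(k)$. The elements $D(y)D(y')^{-1}$ form an irreducible symmetric set containing $1$. So they generate a closed connected subgroup, and products of $d$ of them are dense in it.

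\begin{lemma}\label{lem block p}
For every $p$ there is a type $\mu$ such that the left flags of the generating blocks of type $\mu$ are dense in $\Fl^3_k$.
\end{lemma}
\begin{proof}
Take a general triple and let $D:=Z_m$ be the product of the first $m$ terms of $(\ast\ast)$. Choose $a$ so large that $\sum_{l<j}\hgt_V(D_l)<p^{n_j}$ for all $j$ and all exterior powers $V$ of $V_0\otimes k$. This choice does not depend on the triple. By Lemma \ref{lem iwahori}, $D$ is a block whose type does not depend on the triple and whose left flag is the triple. In view of Lemma \ref{lem general}, it remains to show that the group $\G'$ generated by the $D(y)D(y')^{-1}$ is $\G_k$.

Let $w\in\PP(V)(k)$ be the Pl\"ucker point of a $\G'$-stable subspace of $V_0\otimes k$. Then $w_m=D^{-1}w$ is constant. Hence $w_j=D_j\cdots D_{m-1}w_m$ is $F_{n_j}$-rational for $j\le m$. By Lemma \ref{lem height}, all these points equal $w$, and $w$ is fixed by the values of every $C_i$. So $\G'$ and $\G_k$ have the same stable subspaces in $V_0\otimes k$.

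The infinite group $\G'(k)$ is the union of an increasing sequence of finite subgroups. Their linear spans in $\operatorname{End}(V_0\otimes k)$ become stationary, so Theorem \ref{thm LP} applies to almost all of their images in $\G^{\mathrm{ad}}(k)$. Thus there are Steinberg endomorphisms $\sigma'$ of arbitrarily large level with at least $\varepsilon|\sigma'|^d$ fixed points in the image of $\G'$, for a constant $\varepsilon>0$. On the other hand, $\sigma'$ is given by polynomials of degree $O(|\sigma'|)$ and has only finitely many fixed points. By B\'ezout's theorem, only $O(|\sigma'|^{\dim\G'})$ of them lie in that image. Hence $\dim\G'=d$.
\end{proof}

\begin{lemma}\label{lem block all}
There is a finite set of types with the following property. For every standard $\sigma$ of sufficiently large level, in any characteristic, there is a generating block $D$ of one of these types with $\sigma(\lf(D))=\rf(D)$.
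\end{lemma}
\begin{proof}
Fix a type $\mu$. For a point $(c_x\B)_x$ of $\Fl^3$, glue the trivial $\G$-torsor on $U$ to the trivial torsors on the formal discs at the points of $S$ by means of $c_x\mu_x(z)^{-1}$. This defines a family of $\G$-torsors on $\PP^1$, trivialized over $U$ and parametrized by the $\ZZ$-scheme $\Fl^3$. The global sections of such a torsor are the inverses of the blocks with right flag $(c_x\B)_x$. Since $H^1(\PP^1,\OO)=0$, the locus where the torsor is trivial is open, and over it the global sections form a $\G$-torsor. So the blocks of type $\mu$ are the points of a smooth $\ZZ$-scheme $\W_\mu$ whose nonempty geometric fibres are irreducible. The maps $\lf$ and $\rf$ are morphisms, and $\rf$ is dominant on each nonempty fibre.

Consider a morphism $\mathcal{Y}\to\mathcal{Z}$ of smooth schemes over a Noetherian base, both of constant relative dimension and with geometric fibres irreducible or empty. The set of points $s$ of the base for which $\mathcal{Y}_s$ is nonempty and dominates $\mathcal{Z}_s$ is open. Indeed, it is the image of the open subset of $\mathcal{Y}$ on which the fibre dimension is at most the difference of the relative dimensions.

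Apply this first over $\W_\mu$, to the maps $U^{2d}\to\G$ given by $\prod_iD(y_i)D(y_i')^{-1}$. It shows that the generating blocks form an open subscheme $\W_\mu^*$. Apply it next over $\ZZ$, to $\lf:\W_\mu^*\to\Fl^3$. It shows that this map is dominant exactly over an open subset of $\operatorname{Spec}\ZZ$. By Lemma \ref{lem block p} these open subsets cover $\operatorname{Spec}\ZZ$ as $\mu$ varies. So finitely many of them suffice.

Now use Theorem \ref{thm H} with $\alpha=\tau\circ\lf$ and $\beta=\rf$ on $\W_\mu^*$, for each of the finitely many pairs $(\mu,\tau)$. If $\tau$ is an exceptional isogeny, we restrict to the fibre over its characteristic.
\end{proof}

For a block $D$, the equation
\[
Z=D\,\sigma(Z)
\]
defines a finite \'etale $\G(k)^\sigma$-torsor over $U$, the pullback of the Lang torsor.

\begin{lemma}\label{lem tame}
Let $D$ be a block of type $\mu$ with $\sigma(\lf(D))=\rf(D)$, where $\sigma=\tau\phi_q$, and let $x\in S$. If $q\ge\|\mu_x\|+2$, the torsor is tamely ramified at $x$. More precisely, let $\nu:=(1-\sigma)^{-1}\mu_x\in X_*(\T)\otimes\ZZ_{(p)}$, and let $n$ be its order modulo $X_*(\T)$. Then an inertia group at $x$ is generated by a conjugate of $(n\nu)(\zeta)$, where $\zeta$ is a primitive $n$-th root of unity.
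\end{lemma}
\begin{proof}
Over $k((z))$ we may replace $D$ by $h^{-1}D\sigma(h)$ for any $h\in\G(\OO_x)$. With $h=\sigma^{-1}(c_x)$ we obtain $D=g\,\mu_x(z)$, and the condition on the flags says that $g(x)\in\B(k)$. By Lang's theorem for $\T$, a further constant change makes $g(x)$ unipotent.

Put $\Theta(h):=\mu_x(z)\sigma(h)\mu_x(z)^{-1}$. We have $\sigma(g)\equiv\sigma(g(x))\bmod z^q$. As $\mu_x$ is strictly dominant, $(\ast)$ gives $\Theta(g)\equiv1\bmod z$. If $h\equiv1\bmod z^i$ with $i\ge1$, then $(\ast)$ gives $\Theta(h)\equiv1\bmod z^{i+1}$. So the product $h:=g\,\Theta(g)\,\Theta^2(g)\cdots$ converges. It satisfies $h=g\,\Theta(h)$, which means $h^{-1}D\sigma(h)=\mu_x(z)$.

Finally, the equation $Z=\mu_x(z)\sigma(Z)$ has the solution $Z=(n\nu)(z^{1/n})$, and $n$ is prime to $p$.
\end{proof}

\begin{thm}\label{thm tame}
For every standard $\sigma$ of sufficiently large level, $\G(k)^\sigma$ is the Galois group of a connected tame cover of $\PP^1_k$ which is unramified outside $\{0,1,\infty\}$. The bound on the level depends only on the root system.
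\end{thm}
\begin{proof}
All constants in this proof depend only on the root system. Take $D$ from Lemma \ref{lem block all}, and a solution $Z\in\G(F^{\mathrm{sep}})$ of $Z=D\sigma(Z)$. Let $\Gamma\subseteq\G(k)^\sigma$ be the Galois group of $F(Z)/F$. This extension is unramified over $U$ and tame by Lemma \ref{lem tame}. We show in two steps that $\Gamma=\G(k)^\sigma$.

\emph{1. Every $\Gamma$-stable subspace of $V_0\otimes k$ is $\G$-stable.}
Put $D_j:=\sigma^j(D)$, and let $p^{n_j}$ be the largest power of $p$ not exceeding $|\sigma|^j$. Then $\sigma^j$ factors through the $p^{n_j}$-power Frobenius map, and $p^{n_j}\ge|\sigma|^j/2$. Moreover $Z=Z_j\sigma^j(Z)$.

Let $v\in\PP(V)(k)$ be the Pl\"ucker point of the subspace. Then $w:=Zv$ is $F$-rational, and $w_j=\sigma^j(Z)v$ is $F_{n_j}$-rational. The local form of a block gives $\hgt_V(D_l)\le c|\sigma|^l$ with a constant $c$. So $\sum_{l<j}\hgt_V(D_l)\le p^{n_j}/2$ for all $j$, once the level is large. By Lemma \ref{lem height}, for large $j$ the point $w_j$ is constant and fixed by all $\sigma^j(D(y)D(y')^{-1})$. These elements generate $\G_k$. Hence $v=w_j$ is fixed by $\G_k$.

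\emph{2. The index of $\Gamma$ is bounded.}
By Theorem \ref{thm LP}, the image of $\Gamma$ in $\G^{\mathrm{ad}}(k)$ lies between $\G^{\mathrm{ad}}(k)^{\sigma'}$ and its derived subgroup, for some $\sigma'$. Let $\sigma''$ be a composite of $\sigma'$ with an inner automorphism which preserves $\B^{\mathrm{ad}}$ and $\T^{\mathrm{ad}}$. Take $\nu$ as in Lemma \ref{lem tame} for $x=0$, and let $s\in\T^{\mathrm{ad}}(k)$ be the image of $(n\nu)(\zeta)$. A conjugate of $s$ is fixed by $\sigma'$. So $\sigma''(s)=\omega(s)$ for an element $\omega$ of the Weyl group, that is,
\[
\sigma''\nu-\omega\nu\in X_*(\T^{\mathrm{ad}}).
\]
This lattice vector is not zero, because $|\sigma''\nu|=|\sigma'|\,|\nu|>|\nu|$. Its length is at most
\[
(|\sigma'|+1)\,|\nu|\le\frac{|\sigma'|+1}{|\sigma|-1}\,|\mu_0|.
\]
Therefore $|\sigma'|\ge\varepsilon|\sigma|$ with a constant $\varepsilon>0$. The bounds on the group orders now show that $\Gamma$ has bounded index in $\G(k)^\sigma$.

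So $\Gamma$ contains a normal subgroup of $\G(k)^\sigma$ of bounded index. For large level all proper normal subgroups are central, and we conclude that $\Gamma=\G(k)^\sigma$.
\end{proof}

There are only finitely many root systems of bounded rank, and only finitely many pairs $(p,\sigma)$ with $\sigma$ standard of bounded level. This proves Theorem C.

\section{$H$-Equivariant Systems}

We return to an arbitrary algebraically closed field $K$. Let $Y_0$ be a smooth projective connected curve over $k$ with a faithful action of a finite group $H$. Put $Y:=Y_0\otimes_kK$ and $L:=K(Y)$. An \textbf{$H$-group} is a connected algebraic group $\G$ over $K$ with an action $g\mapsto{}^\eta g$ of $H$. An element $C\in\G(L)$ is \textbf{$H$-equivariant} if $C(\eta y)={}^\eta C(y)$ for all $\eta\in H$.

The $H$-stable tori of an $H$-group need not generate it. We therefore use tori which vary along the curve.

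\begin{lemma}\label{lem interpolation}
Let $Y'\subset Y$ be an $H$-stable affine open set on which $H$ acts freely, and let $y_0\in Y'$. Let $\U$ be a unipotent $H$-group. Then every element of $\U(K)$ is the value at $y_0$ of an $H$-equivariant morphism $Y'\to\U$.
\end{lemma}
\begin{proof}
We use induction on $\dim\U$. Let $\mathcal{A}\subseteq\U$ be a nontrivial $H$-stable connected central subgroup of exponent $p$. It is a vector group. With $R:=\OO(Y')$, the sequence
\[
1\to\mathcal{A}(R)\to\U(R)\to(\U/\mathcal{A})(R)\to1
\]
is exact, since $Y'$ is affine. The group $H$ acts on its terms through $Y'$ and $\U$ together, and the invariants are the equivariant morphisms.

We claim that $H^1(H,\mathcal{A}(R))=0$. It suffices to treat a Sylow $p$-subgroup $P$ of $H$. The group $\mathcal{A}\rtimes P$ is unipotent, hence nilpotent. So the iterated commutators $[\mathcal{A},P,\dots,P]$ form a finite filtration of $\mathcal{A}$ whose quotients are vector groups with trivial action. Thus the $P$-module $\mathcal{A}(R)$ is a successive extension of copies of $R$. Since $R/R^P$ is a Galois extension of rings, $H^1(P,R)=0$. This proves the claim.

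Consequently equivariant morphisms to $\U/\mathcal{A}$ lift to equivariant morphisms to $\U$, and it remains to treat an element $g\in\mathcal{A}(K)$. Choose a morphism $Y'\to\mathcal{A}$ with value $g$ at $y_0$ and value $0$ at the other points of the orbit of $y_0$. The sum of its $H$-translates is as required.
\end{proof}

\begin{prop}\label{prop equivariant}
Let $\G$ be an $H$-group which is generated by tori. Suppose that $H$ preserves a Borel subgroup $\B$ and a maximal torus $\T\subseteq\B$. Then there is a system of $H$-equivariant elements of $\G(L)$ which is Fuchsian and has group $\G$.
\end{prop}
\begin{proof}
We may assume $\G\ne1$. Choose a nonempty $H$-stable finite set $\Sigma\subset Y_0(k)$ containing all points with nontrivial stabilizer, and a point $y_0\in Y_0(k)\setminus\Sigma$. The proof has five steps.

\emph{1. The varying tori.}
Let $\B^-\supseteq\T$ be the Borel subgroup which is opposite to $\B$ modulo the unipotent radical of $\G$. The unipotent radicals $\U^+,\U^-$ of $\B,\B^-$ are $H$-stable, and $\G=\langle\U^+,\U^-\rangle\T$. As $\G$ is generated by tori, there are $g_1,\dots,g_m\in\langle\U^+,\U^-\rangle$ and cocharacters $\lambda_1,\dots,\lambda_m$ of $\T$ such that the groups $g_i\lambda_i(\mathbb{G}_m)g_i^{-1}$ generate $\G$. Multiplying morphisms given by Lemma \ref{lem interpolation}, we find equivariant morphisms $v_i:Y\setminus\Sigma\to\G$ with $v_i(y_0)=g_i$.

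Let $c$ be the maximum of the numbers $\|{}^\eta\lambda_i\|$. Choose a model of $Y_0$ over a finite field $\mathbb{F}_q$ with $q>2c$, over which the action of $H$ and all points of $\Sigma\cup\{y_0\}$ are defined. Its Frobenius map gives a bijective $K$-morphism $\phi:Y\to Y$ which commutes with $H$ and satisfies $\phi^*L=L^q$. Put $u_i:=v_i\circ\phi$. Then $u_i$ is equivariant, $u_i(y_0)=g_i$, and
\[
u_i\equiv u_i(x)\bmod z^q\qquad\text{at every }x\notin\Sigma.
\]
Choose $N\ge1$ larger than twice the order of any pole of the matrices $u_i^{\pm1}$.

\emph{2. The functions.}
There are nonconstant $f_1,\dots,f_m\in k(Y_0)$ such that $f_i\equiv1\bmod z^N$ at each point of $\Sigma$, and such that all zeros and poles of all the $f_i$ are simple and lie in pairwise distinct $H$-orbits.

To see this, take a line bundle of large degree on $Y_0$ with a trivializing section over the divisor $N\Sigma$. Consider the affine space of global sections extending it. For $x\notin\Sigma$ and $\eta\in H$, including $\eta=1$, vanishing on the divisor $[x]+[\eta x]$ is a condition of codimension two. So the zeros of a general member are simple, lie in distinct orbits, and avoid any given finite set. Choose $2m$ members one after another, each avoiding the orbits of the earlier zeros, and take quotients in pairs.

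\emph{3. The system.}
Define equivariant elements $R_i\in\T(L)$ and $C_i\in\G(L)$ by
\[
R_i(y):=\prod_{\eta\in H}({}^\eta\lambda_i)\bigl(f_i(\eta^{-1}y)\bigr),\qquad C_i:=u_iR_iu_i^{-1}.
\]
Let $S_i$ be the union of the orbits of the zeros and poles of $f_i$, and let $S$ be the union of the disjoint sets $S_i$. By the choice of $N$, the map $C_i$ is regular with value $1$ at the points of $\Sigma$. So it is regular outside $S_i$.

For $x\in S\setminus S_i$ the values $f_i(\eta^{-1}x)$ lie in $k^\times$. Hence $C_i(x)$ has finite order. Let $e$ be a common multiple of all these orders. Let $i(0),i(1),\dots$ be the periodic sequence whose period consists of $e$ times the index $1$, then $e$ times the index $2$, and so on up to $m$. Let $\psi$ be a positive power of $\phi$ which fixes each point of $S$, and let $Q$ be its degree. Put
\[
Q_j:=Q^{j^2}=p^{n_j},\qquad D_j:=C_{i(j)}\circ\psi^{j^2}.
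\]
This is a system of equivariant elements on $Y\setminus S$.

\emph{4. The system is Fuchsian.}
Let $x\in S_i$. Exactly one of the functions $f_i\circ\eta^{-1}$ is not a unit at $x$, and it has order $\pm1$. Let $\T_x$ and $\nu$ be the conjugates of $\T$ and of the corresponding cocharacter $\pm{}^\eta\lambda_i$ by $u_i(x)$. Then $\|\nu\|\le c$. We claim that
\[
Z_j\in\G(\OO_x)\,\nu(z)^{a_j}\,b_j,\qquad a_j:=\sum_{l<j,\ i(l)=i}Q_l,\qquad b_j:=\prod_{l<j,\ i(l)\ne i}C_{i(l)}(x),
\]
where the product is taken in the order of increasing $l$. This is clear for $j=0$. For the induction step note that $a_j\le2Q_j/Q$, so that $ca_j<Q_j$.

If $i(j)\ne i$, then $D_j\equiv C_{i(j)}(x)\bmod z^{Q_j}$, and the claim for $j+1$ follows from $(\ast)$.

If $i(j)=i$, then $b_j$ is a product of $e$-th powers of elements $C_{i'}(x)$. So $b_j=1$. Further
\[
D_j=g\,\epsilon\,\nu(z)^{Q_j}g^{-1}\qquad\text{with }\epsilon\in\T_x(\OO_x),\quad g\equiv1\bmod z^{qQ_j},
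\]
namely with $g=(u_i\circ\psi^{j^2})\,u_i(x)^{-1}$. Since $c(a_j+Q_j)<qQ_j$, we can use $(\ast)$ to move $g$ to the left of $\nu(z)^{a_j}$, and $g^{-1}$ to the left of $\nu(z)^{a_j+Q_j}$. The factor $\epsilon$ commutes with $\nu(z)$. This proves the claim, and Lemma \ref{lem fuchsian} applies.

\emph{5. The group of the system is $\G$.}
We check the conditions of Proposition \ref{prop group}. The first holds because $\hgt_V(D_l)=O(Q_l)$, and the second holds at the points of $\Sigma$. For the third, let $\G'$ be the closed subgroup generated by the values of the $C_i$. Then $C_i\in\G'(L)$.

A character $\chi$ of $\T$ with $\chi(R_i)=1$ satisfies $\langle\chi,\lambda_i\rangle=0$, as one sees at a zero of $f_i$. Hence the Zariski closure in $\T_L$ of the cyclic group generated by $R_i$ contains the image of $\lambda_i$. It follows that $u_i\lambda_i(s)u_i^{-1}\in\G'(L)$ for all $s\in K^\times$. Evaluation at $y_0$ gives $g_i\lambda_i(s)g_i^{-1}\in\G'(K)$. So $\G'=\G$.
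\end{proof}

\section{The Fuchsian Embedding Theorem}

Let $L/F$ be a finite Galois extension and $\beta:\G\to\Gal(L/F)$ an epimorphism of algebraic groups. A \textbf{proper Fuchsian solution} of this embedding problem is a Fuchsian IPV-extension $E/F$ containing $L$, together with an isomorphism of its Galois group onto $\G$ under which restriction to $L$ becomes $\beta$.

\begin{thm}\label{thm semidirect}
Let $L/F$ be a finite Galois extension with group $H$, and let $\G$ be an $H$-group. Let $E/L$ be the IPV-extension of a system of $H$-equivariant elements of $\G(L)$ with group $\G$. Then $E/F$ is an IPV-extension with group $\G\rtimes H$, and restriction to $L$ is the projection onto $H$.
\end{thm}
\begin{proof}
\cite{Mat01}, Theorem 8.2; the statement is also given in \cite{Ern11}, Section 5.
\end{proof}

\begin{thm}\label{thm embedding}
Let $L_0/F_0$ be a tame Galois extension of function fields in one variable over $k$, and let $L/F$ be obtained from it by extending the constants to $K$. Let $\beta:\G\to\Gal(L/F)$ be an epimorphism with kernel $\G^\circ$. Then the embedding problem has a proper Fuchsian solution if and only if $\G^\circ$ is generated by tori.
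\end{thm}
\begin{proof}
The condition is necessary by Proposition \ref{prop necessary}. Suppose that it holds. Choose a Borel subgroup $\B$ of $\G^\circ$ and a maximal torus $\T\subseteq\B$. All such pairs are conjugate under $\G^\circ$, so the normalizer of the pair meets every component of $\G$. By \cite{BS64}, Lemme 5.11, this normalizer contains a finite subgroup $H$ with $\G=\G^\circ H$.

The extension $L_0/F_0$ corresponds to a quotient of the tame fundamental group of an affine curve over $k$. This profinite group is projective \cite{ESS22}. So the quotient map lifts to a homomorphism into $H$. We replace $H$ by its image, which keeps $\G=\G^\circ H$. We obtain a tame Galois extension $L'/F$ with group $H$ which is defined over $k$, contains $L$, and induces $\beta|_H$.

Proposition \ref{prop equivariant} gives an $H$-equivariant system whose IPV-extension $E'/L'$ is Fuchsian with group $\G^\circ$. By Theorem \ref{thm semidirect}, $E'/F$ is the IPV-extension of an ID-module $M$ and has group $\G^\circ\rtimes H$. The module $M\otimes_FL'$ is trivialized by $E'$, so it is Fuchsian. By Lemma \ref{lem descent}, $M$ is Fuchsian. The fixed field of the kernel of the multiplication map $\G^\circ\rtimes H\to\G$ is therefore a proper Fuchsian solution.
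\end{proof}

For $K=\Fbar$ the theorem covers all function fields in one variable and all their tame Galois extensions. It remains to deduce Theorem A.

\begin{proof}[Proof of Theorem A]
Let $\G$ be a Fuchsian Galois group over $K(t)$. By Proposition \ref{prop necessary}, $\G^\circ$ has no quotient $\mathbb{G}_a$. A quotient $\ZZ/p\ZZ$ of $\G$ would give a connected cyclic cover of $\PP^1$ of degree $p$ which is tame, and hence unramified. There is no such cover.

Conversely, suppose that $\G$ satisfies the two conditions. The elements of order prime to $p$ generate a normal subgroup of $\G/\G^\circ$ whose quotient is a $p$-group. This quotient must be trivial. So $\G/\G^\circ$ has generators $\gamma_1,\dots,\gamma_n$ of order prime to $p$. By the half Riemann existence theorem (\cite{Pop94}; see also \cite{Har03}), there is a connected $\G/\G^\circ$-Galois cover of $\PP^1$ over the algebraic closure of $k((s))$ whose inertia groups are conjugate to the groups $\langle\gamma_i\rangle$. Spread it out over a $k$-variety and specialize at a general $k$-point. This gives a tame Galois extension of $k(t)$ with group $\G/\G^\circ$. Since $\G^\circ$ is generated by tori, Theorem \ref{thm embedding} provides a Fuchsian IPV-extension of $K(t)$ with group $\G$.
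\end{proof}

\end{document}
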